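\documentclass{amsart}
\usepackage{amssymb,amsmath,amsthm,hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\DeclareMathOperator{\Real}{Re}
\DeclareMathOperator{\Imag}{Im}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\sech}{sech}
\DeclareMathOperator{\adj}{adj}
\newcommand{\R}{\mathbb{R}}
\newcommand{\calS}{\mathcal{S}}
\newcommand{\calG}{\mathcal{G}}
\newcommand{\calO}{\mathcal{O}}
\newcommand{\calT}{\mathcal{T}}
\newcommand{\sfm}{\mathsf{m}}
\newcommand{\sfp}{\mathsf{p}}
\newcommand{\lam}{\lambda}
\newcommand{\Lam}{\Lambda}
\newcommand{\jx}{\langle x\rangle}

\begin{document}

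\title[Blow-up for the Driven DNLS Equation]{Stable Blow-up for the Derivative Nonlinear Schr\"odinger Equation under Arbitrarily Weak Linear Driving}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The derivative nonlinear Schr\"odinger equation (DNLS) on the line is globally well-posed for data of any size. We prove that this property can be destroyed by arbitrarily small, bounded, translation-invariant linear perturbations. An open set of initial data leads to blow-up in finite time for DNLS driven by a Fourier multiplier whose limits at $\pm\infty$ satisfy two explicit inequalities. The same holds for the Chen--Lee--Liu and Gerdjikov--Ivanov forms of DNLS with any constant gain. The blow-up profile is the algebraic soliton, and the mass threshold $4\pi$ is sharp. For a range of multipliers the soliton reaches spatial infinity at the blow-up time, and every sufficiently large power $(T-t)^{-\beta}$ occurs as a stable blow-up rate. The proof follows one eigenvalue of the Kaup--Newell problem as it approaches the continuous spectrum.
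\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

The derivative nonlinear Schr\"odinger equation (DNLS)
\begin{equation}\label{DNLS}
iu_t+u_{xx}+i(|u|^2u)_x=0
\end{equation}
governs long Alfv\'en waves of small amplitude in a magnetized plasma \cite{M76}. It belongs to a family of gauge-equivalent equations. For $\nu\in\R$, let
$$\calG_\nu u=u\exp\Big(i\nu\int_{-\infty}^x|u|^2\,dy\Big).$$
The function $\psi=\calG_\nu u$ solves the Chen--Lee--Liu equation
\begin{equation}\label{CLL}
\psi_t=X(\psi),\qquad X(\psi)=i\psi_{xx}-|\psi|^2\psi_x,
\end{equation}
exactly when $iu_t+u_{xx}+\mathcal N_\nu(u)=0$, where
$$\mathcal N_\nu(u)=i(1+2\nu)|u|^2u_x+2i\nu u^2\bar u_x+\nu(\nu-\tfrac12)|u|^4u .$$
The choice $\nu=1/2$ gives \eqref{DNLS}, and $\nu=-1/2$ gives the Gerdjikov--Ivanov equation. The scaling $u\mapsto\Lam^{1/2}u(\Lam x,\Lam^2t)$ preserves each of these equations as well as the mass $M(u)=\|u\|_2^2$.

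Whether large solutions of DNLS can blow up was an open question for a long time. Global existence in $H^1(\R)$ was proved by Hayashi and Ozawa \cite{HO92} for $M<2\pi$ and by Wu \cite{Wu15} for $M<4\pi$. Liu, Perry, and Sulem \cite{LPS16} used inverse scattering to treat soliton-free data in a weighted Sobolev space, and the spectral restrictions were removed in \cite{PSS17,JLPS20}. Bahouri and Perelman \cite{BP22} proved global well-posedness in $H^{1/2}(\R)$. Harrop-Griffiths, Killip, Ntekoume, and Vi\c{s}an \cite{HKNV} reached $L^2(\R)$, and the periodic problem in $H^1$ has now been settled as well \cite{BP26}.

All of these results for general large data use the Lax pair of Kaup and Newell \cite{KN78}. The polynomial conservation laws do not suffice because of the \emph{algebraic soliton}, the solution $e^{it}Q(x-2t)$ of \eqref{CLL} with
\begin{equation}\label{Q}
Q(x)=\frac{2\sqrt2\,e^{ix}}{1+2ix}.
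\end{equation}
Its mass is $4\pi$ and all its other polynomial conserved quantities vanish, so none of them detects its scale.

Since DNLS is an approximate model, one would like to know whether global existence survives when lower-order terms are restored. For defocusing critical Schr\"odinger equations, such terms can be treated perturbatively once the global theory is known (see \cite{TVZ07}). We show in this paper that DNLS behaves differently: a linear term which is bounded on every Sobolev space, with norm as small as we please, can cause stable blow-up.

\subsection{The Driven Equation}

Let $D=-i\partial_x$. We study
\begin{equation}\label{driven}
iu_t+u_{xx}+\mathcal N_\nu(u)=i\,\Gamma(D)u ,
\end{equation}
in which $\Gamma(\xi)$ is the linear growth rate at wave number $\xi$. Equations of this type model Alfv\'en waves subject to growth and damping \cite{Sp86,GP87}. We assume throughout that $\Gamma$ is real-valued and smooth, that $\Gamma$ and its derivatives are bounded, and that for some constants $\gamma_\pm$
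$$|\Gamma(\xi)-\gamma_\pm|\le C/|\xi|,\qquad \pm\xi\ge1.$$
Thus $\gamma_+$ and $\gamma_-$ are the growth rates of short waves of the two circular polarizations. Let $\Gamma_\infty$ be the Fourier multiplier with symbol $\gamma_\pm$ for $\pm\xi>0$, let $Q_\nu=\calG_\nu^{-1}Q$, and write $\langle f,g\rangle=\Real\int\bar fg\,dx$. The rates at which the driving feeds mass and momentum into a narrow algebraic soliton are measured by
\begin{equation}\label{mp}
\sfm=2\langle Q_\nu,\Gamma_\infty Q_\nu\rangle,\qquad
\sfp=2\langle DQ_\nu+2\nu|Q|^2Q_\nu,\Gamma_\infty Q_\nu\rangle .
\end{equation}
Our hypothesis on the driving is
\begin{equation}\label{hyp}
\sfm>0,\qquad \beta:=1-\sfp/\sfm>0 .
\end{equation}
Neither \eqref{hyp} nor the value of $\beta$ changes if $\Gamma$ is multiplied by a small positive constant.

\subsection{Solitons of Nearly Critical Mass}

The exponentially decaying solitons of DNLS are labeled by an eigenvalue $\lam=\Lam e^{2i\theta}$ in the upper half-plane. They have mass $4\pi-8\theta$ and momentum $-4\Lam\sin2\theta$. As $\theta\to0$ they tend to an algebraic soliton of width $1/\Lam$. If a solution of \eqref{driven} remained a pure soliton with $\theta$ small and $\Lam$ large, the balance of mass and momentum would give
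\begin{equation}\label{formal}
8\frac{d\theta}{dt}\approx-\sfm,\qquad 8\frac{d(\Lam\theta)}{dt}\approx-\sfp\Lam,
\qquad\text{and hence}\qquad \Lam\approx C\theta^{-\beta}.
\end{equation}
Under \eqref{hyp}, $\theta$ would vanish in finite time and $\Lam$ would become infinite.

This is the formal adiabatic approximation of soliton perturbation theory \cite{KM77,WM84}. It degenerates as $\theta\to0$, since the eigenvalue merges with the continuous spectrum and the tail of the soliton becomes too long to follow the accelerating core. We do not expect \eqref{formal} to hold up to the blow-up time when $\beta$ is small.

Our proof therefore combines two estimates. First, we justify \eqref{formal}, after averaging in time, whenever $\theta$ is larger than a small negative power of $\Lam$. The radiation is allowed to have mass much larger than $\theta$. This shows that the solution cannot leave a region $\theta\le2\Lam^{-\delta}$. Second, inside that region, one of the higher energies of DNLS obeys a superlinear differential inequality, however small $\theta$ may be.

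\subsection{Summary of Results}

In what follows $j$ denotes the least integer such that $j\ge2$ and $2j\beta>1$. Thus $j=2$ whenever $\beta>1/4$. We write $T$ for the maximal forward time of existence of a solution.

\begin{theorem}\label{thm:main}
Assume \eqref{hyp} and let $\varepsilon>0$. There is a nonempty open set $\calO\subset H^j(\R)$ of functions with mass less than $4\pi$ such that every solution of \eqref{driven} with initial data in $\calO$ satisfies
$$T<\infty,\qquad \lim_{t\to T}\|u_x(t)\|_2=\infty,\qquad \sup_{t<T}M(u(t))\le4\pi+\varepsilon .$$
If the initial data belong to $\calO\cap\calS(\R)$, there are real functions $\Lam(t)\to\infty$, $x_0(t)$, and $\varphi(t)$ such that
$$u(x,t)=e^{i\varphi(t)}\Lam(t)^{1/2}\big(Q_\nu+r(t)\big)\big(\Lam(t)(x-x_0(t))\big),$$
where $\|r(t)\|_\infty+\|r_x(t)\|_{H^{j-1}}\to0$ and $\limsup\|r(t)\|_2^2\le\varepsilon$ as $t\to T$. Moreover:
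\begin{itemize}
\item[(i)] $\Lam(t)\ge c\,(T-t)^{-\beta}$ for some $c>0$.
\item[(ii)] If $\beta\ge1$, then $x_0(t)\to+\infty$ as $t\to T$.
\item[(iii)] There is an absolute constant $\beta_0>1$ such that, if $\beta>\beta_0$, then for some $C_0>0$ depending on the solution,
$$\Lam(t)\sim C_0(T-t)^{-\beta},\qquad x_0(t)\sim\frac{2C_0}{\beta-1}(T-t)^{1-\beta}\qquad\text{as }t\to T.$$
\end{itemize}
\end{theorem}

The numbers \eqref{mp} can be computed in the cases of main interest.

\begin{corollary}\label{cor}
\emph{(a)} The conclusions of Theorem \ref{thm:main} hold for
$$iu_t+u_{xx}+i(|u|^2u)_x=i\,\Gamma(D)u$$
whenever $-\frac{e-2}{2}\gamma_+<\gamma_-<\frac{3-e}{3}\gamma_+$, in particular when $\gamma_+>0=\gamma_-$. Here $e$ is Euler's number, and
\begin{equation}\label{betaKN}
\beta=\frac{(3-e)\gamma_+-3\gamma_-}{(e-2)\gamma_++2\gamma_-}
\end{equation}
takes every positive value on this range.

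\emph{(b)} For constant gain $\Gamma\equiv\gamma>0$, they hold whenever $\nu<1/4$, with $\beta=1-4\nu$. This includes the Chen--Lee--Liu equation $(\beta=1)$ and the Gerdjikov--Ivanov equation $(\beta=3)$. In these cases there are open sets of blow-up data with arbitrarily small mass.
\end{corollary}

The mass $4\pi$ in Theorem \ref{thm:main} cannot be lowered. This is a simple consequence of an inequality of Guo and Wu \cite{GW17}.

\begin{proposition}\label{prop:threshold}
For any $\nu$ and $\Gamma$, an $H^2$ solution of \eqref{driven} with $\sup_{t<T}M(u(t))<4\pi$ has $T=\infty$.
\end{proposition}

\begin{remark}
We do not determine the exact blow-up rate when $\beta\le\beta_0$, and we have not tried to optimize $\beta_0$. Nor do we claim global existence when \eqref{hyp} fails. In particular, the theorem says nothing about damping, or about constant gain in \eqref{DNLS}, for which $\beta=-1$. The dependence on $\nu$ reflects the fact that $\calG_\nu$ does not commute with the driving.
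\end{remark}

We know of no earlier proof of blow-up for a bounded linear perturbation of DNLS on the line. Wu \cite{Wu13} proved blow-up on a half-line by a virial argument. Numerical studies found blow-up for supercritical powers \cite{LSS13}, and a ``quasicollapse'' for weakly dissipative DNLS on a nonzero background \cite{SLPS10}. For the critical generalized KdV equation, Martel, Merle, and Rapha\"el \cite{MMR15} obtained a continuum of blow-up rates by prescribing the tail of the initial data. In Theorem \ref{thm:main}(iii) the exponent is fixed by the equation. Rigorous perturbation theory for other integrable equations includes the work of Deift and Zhou \cite{DZ02} on defocusing NLS, and of Holmer \cite{Hol11} and Westdorp and Hupkes \cite{WH24} on KdV solitons.

Our main tool is the B\"acklund transformation which removes an eigenvalue. It was applied to the Cauchy problem for DNLS in \cite{PSS17,BP22,HKV23}, and to the stability of NLS solitons in \cite{MP12}. The closest work to ours is the recent proof by Shen, Wu, and Yang \cite{SWY26} that the algebraic soliton is orbitally stable under the unperturbed flow. They remove an eigenvalue near the real axis, bound the transformed function by its mass and energy, and recover $Q$ by compactness. Proposition \ref{prop:profile} below is a quantitative form of that argument. The new ingredients are polynomial bounds on the derivative of the B\"acklund map as $\theta\to0$ (Proposition \ref{prop:B}), the averaging theorem which they yield (Proposition \ref{prop:avg}), and the blow-up argument itself.

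The paper is organized as follows. Section \ref{sec:prelim} recalls the local theory, the Lax pair, and the conservation laws. Section \ref{sec:B} studies the B\"acklund map. Section \ref{sec:profile} identifies the blow-up profile, and Section \ref{sec:avg} derives the motion of the eigenvalue. Theorem \ref{thm:main} is proved in Section \ref{sec:blowup}. Appendix \ref{app:gauge} contains the computations for Corollary \ref{cor}, and Appendix \ref{app:darboux} verifies the algebraic identities used in Section \ref{sec:B}.

A word on notation may help the reader. The letter $u$ denotes a solution of \eqref{driven}, $\psi=\calG_\nu u$ is its gauge transform, and $w$ is the B\"acklund transform of $\psi$. An eigenvalue is written in three ways:
\begin{equation}\label{lam}
\lam=2\zeta^2=\Lam e^{2i\theta}=k+i\kappa,\qquad \theta=\arg\zeta\in(0,\pi/2).
\end{equation}
A superscript $\sharp$ indicates that a function has been centered and rescaled so that $\Lam=1$.

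\section{Preliminaries}\label{sec:prelim}

\subsection{Notations}

We write $\jx=(1+x^2)^{1/2}$, $\sigma=\operatorname{diag}(1,-1)$, and $p(\psi)=\Imag(\bar\psi\psi_x)$. A prime denotes $\partial_x$. Unless otherwise stated, the positive constants $c$, $C$, and $\epsilon$ depend only on $\nu$ and $\Gamma$ and may change from line to line. In particular, $O(\theta^\epsilon)$ stands for a quantity bounded by a constant times a fixed positive power of $\theta$.

\subsection{The Cauchy Problem}

In terms of $\psi=\calG_\nu u$, equation \eqref{driven} becomes
\begin{equation}\label{drivenCLL}
\psi_t=X(\psi)+F,\qquad
F=e^{i\nu\int_{-\infty}^x|u|^2}\,\Gamma(D)u+2i\nu\psi\int_{-\infty}^x\Real\big(\bar u\,\Gamma(D)u\big)dy .
\end{equation}
Here $F$ is the derivative of $\calG_\nu$ at $u$ in the direction $\Gamma(D)u$. The map $\calG_\nu$ is a homeomorphism of each $H^l$, $l=0,1,2,\dots$, and it preserves $\calS$. On sets of bounded mass, $\|u_x\|_2$ and $\|\psi_x\|_2$ are comparable.

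\begin{lemma}\label{lem:LWP}
For initial data in $H^l$, $l\ge2$, equation \eqref{drivenCLL} has a unique maximal solution in $C([0,T),H^l)$. It depends continuously on the data on compact subintervals of $[0,T)$. The time $T$ is bounded below in terms of $\nu$ and upper bounds for $\|\psi(0)\|_{H^2}$ and $\|\Gamma\|_\infty$. Schwartz data give solutions in $C^1([0,T),\calS)$.
\end{lemma}

\begin{proof}
This is the classical energy method (see \cite{TF80} for $\Gamma=0$). The map $\psi\mapsto F$ is Lipschitz on bounded sets of every $H^l$, $l\ge0$. The first-order term in $X$ has a real coefficient, so one integration by parts and the Moser inequalities give
$$\frac{d}{dt}\|\psi\|_{H^l}^2\le C\big(\|\psi\|_{H^2},\|\Gamma\|_\infty\big)\|\psi\|_{H^l}^2 .$$
The analogous estimate holds in $L^2$ for the difference of two $H^2$ solutions. Parabolic regularization and the Bona--Smith argument give existence, uniqueness, and continuity. Finally, $[x,\Gamma(D)]=i\Gamma'(D)$ is bounded, so the norms $\|x^m\psi\|_{H^l}$ are estimated in the same way, for all $l$, by induction on $m$.
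\end{proof}

\subsection{The Lax Pair}\label{sec:lax}

In the gauge \eqref{CLL}, the Kaup--Newell pair is $f_x=Uf$, $f_t=Vf$, where
$$U=U_\psi(\eta)=i\big(\eta^2+\tfrac14|\psi|^2\big)\sigma+\eta\begin{pmatrix}0&\psi\\ \bar\psi&0\end{pmatrix}$$
and
\begin{multline*}
V=V_\psi(\eta)=-i\big(2\eta^4+\eta^2|\psi|^2+\tfrac12p(\psi)+\tfrac18|\psi|^4\big)\sigma\\
-\eta\big(2\eta^2+\tfrac12|\psi|^2\big)\begin{pmatrix}0&\psi\\ \bar\psi&0\end{pmatrix}
+i\eta\begin{pmatrix}0&\psi_x\\ -\bar\psi_x&0\end{pmatrix}.
\end{multline*}
Indeed, with $\mathcal E=\psi_t-X(\psi)$,
\begin{equation}\label{zc}
U_t-V_x+[U,V]=\tfrac i2\Real(\bar\psi\mathcal E)\,\sigma+\eta\begin{pmatrix}0&\mathcal E\\ \bar{\mathcal E}&0\end{pmatrix}.
\end{equation}

We recall some standard facts \cite{KN78,LPS16,BP22}. Let $\psi\in\calS$ and let $\eta$ lie in the closed first quadrant. The Jost solutions $g^\pm$ of $g'=U_\psi(\eta)g$ are determined by
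$$e^{-i\eta^2x}g^+\to(1,0)^T\quad(x\to+\infty),\qquad e^{i\eta^2x}g^-\to(0,1)^T\quad(x\to-\infty).$$
They and $a(\eta)=\det(g^+,g^-)$ are jointly continuous in $(\eta,\psi)$. In the open quadrant they are analytic in $\eta$ and smooth in $\psi$. For real $\eta$, the quantity $|g_2^-|^2-|g^-_1|^2$ is constant in $x$, so that
\begin{equation}\label{a1}
|a(\eta)|\ge1,\qquad \eta\ge0 .
\end{equation}

We call $\lam=2\zeta^2$ an \emph{eigenvalue} of $\psi$ if $\zeta$ is a zero of $a$ in the open quadrant. In that case $g^-=bg^+$ for a constant $b\neq0$, and any nonzero multiple $f$ of this solution is an \emph{eigenfunction}. We set
$$x_*=\kappa^{-1}\log|b| .$$
Along \eqref{CLL}, $a$ is conserved and $db/dt=-4i\zeta^4b$. Hence
\begin{equation}\label{free}
\frac{d\lam}{dt}=0,\qquad \frac{dx_*}{dt}=2k\qquad\text{when }\Gamma=0.
\end{equation}

\subsection{Conservation Laws}

Solutions of \eqref{CLL} satisfy, with $p=p(\psi)$,
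\begin{equation}\label{local}
\partial_t|\psi|^2+\partial_x\big(2p+\tfrac12|\psi|^4\big)=0,\qquad
\partial_tp+\partial_x\big(2|\psi_x|^2+|\psi|^2p-\tfrac12\partial_x^2|\psi|^2\big)=0 .
\end{equation}
To obtain the higher conservation laws, let $\mu=2\eta^2$ and write $g_1^-/g_2^-=i\eta R/\mu$. Then
\begin{equation}\label{logg}
(\log g_2^-)'=-\tfrac i2\mu-\tfrac i4|\psi|^2+\tfrac i2\bar\psi R .
\end{equation}
The Riccati equation for $R$ gives $R\sim\sum_{l\ge0}R_l\mu^{-l}$ as $\mu\to i\infty$, where
$$R_0=\psi,\qquad R_{l+1}=DR_l-\tfrac12|\psi|^2R_l+\tfrac12\bar\psi\sum_{m=0}^lR_mR_{l-m}.$$
Since $a$ is conserved by \eqref{CLL}, so are the functionals $H_l(\psi)=\langle\psi,R_l\rangle$. The first three are the mass, the momentum, and the energy:
$$H_0=M,\qquad H_1=\int p\,dx,\qquad H_2=\int\big(|\psi_x|^2+\tfrac12|\psi|^2p\big)dx .$$

Let $H_l^\nu=H_l\circ\calG_\nu$. This functional is homogeneous of degree $l$ under scaling. It is the sum of $\langle u,D^lu\rangle$ and of integrals of monomials with $2m$ factors and $l+1-m$ derivatives, where $m\ge2$. If $l\le2j$, we integrate by parts so that in each monomial no factor carries more than $j$ derivatives. At most one factor then carries exactly $j$.

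\begin{lemma}\label{lem:H}
\emph{(i)} For $u\in H^j$,
\begin{equation}\label{GN}
\big|H_{2j}^\nu(u)-\|D^ju\|_2^2\big|\le\tfrac14\|D^ju\|_2^2+C\|u\|_{4j+2}^{4j+2}.
\end{equation}
There is $\alpha\in(0,1/10]$, depending only on $j$, such that $H_{2j}(\psi)\ge\frac12\|D^j\psi\|_2^2$ whenever $M(\psi)\le4\alpha$.

\emph{(ii)} Let $2\le l\le2j$. For $u_1,u_2,h_1,h_2$ in a bounded subset of $H^j$,
$$\big|dH_l^\nu(u_1)[h_1]-dH_l^\nu(u_2)[h_2]\big|\le C\big(\|D^j(u_1-u_2)\|_2+\|D^j(h_1-h_2)\|_2\big)^{1/(2j)} .$$

\emph{(iii)} If $\psi\in\calS$, $M(\psi)<\pi$, and $k>0$, then $H_4(\psi)-2kH_3(\psi)+k^2H_2(\psi)\ge0$.
\end{lemma}

\begin{proof}
(i) By the H\"older and Gagliardo--Nirenberg inequalities, the integral of a monomial with $2m$ factors and $L=2j+1-m$ derivatives is at most $C\|u\|_{4j+2}^{2m-L/j}\|D^ju\|_2^{L/j}$. Young's inequality gives \eqref{GN}. The second claim follows from $\|\psi\|_{4j+2}^{4j+2}\le CM(\psi)^{2j}\|D^j\psi\|_2^2$.

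(ii) By interpolation, the right-hand side bounds the $L^\infty$ norms of the two differences, and the $L^2$ norms of their derivatives of orders $1,\dots,j$. In the quadratic term we may put at least one derivative on each factor. In the other terms we estimate two factors in $L^2$ and the rest in $L^\infty$, placing an undifferentiated difference in $L^\infty$.

(iii) We use the trace formulas of \cite{HKV23}, as stated in \cite[Section 2.3]{BP26}. In our notation they say that, for $\psi\in\calS$ with eigenvalues $\lam_m$ counted with multiplicity, there is a positive measure $\omega$ on $\R$ such that
$$M=\int d\omega+4\sum_m(\pi-\arg\lam_m),\qquad H_l=\int\xi^l\,d\omega-\frac4l\sum_m\Imag\lam_m^l\quad(l\ge1).$$
If $M<\pi$, then $\pi-\arg\lam_m<\pi/4$. Each eigenvalue therefore makes a nonnegative contribution to $H_4$, $-H_3$, and $H_2$. The measure contributes $\int\xi^2(\xi-k)^2d\omega\ge0$.
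\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:threshold}]
Along \eqref{driven} we have
\begin{equation}\label{dH}
\frac{d}{dt}H^\nu_l(u)=dH_l^\nu(u)[\Gamma(D)u].
\end{equation}
For $H^2$ solutions and $l\le4$ this follows by approximation. Since the mass is bounded, the Gagliardo--Nirenberg inequality bounds the right-hand side by $C\|u_x\|_2$, $C\|u_x\|_2^2$, and $C\|u_{xx}\|_2^2$ for $l=1$, $2$, and $4$. By \cite[Lemma 2.2]{GW17}, if $M(u)\le M_0<4\pi$, then
$$\|u_x\|_2^2\le C(M_0)\big(H^\nu_1(u)^2+|H^\nu_2(u)|\big).$$
Gronwall's inequality now bounds $\|u\|_{H^1}$ on finite time intervals. By \eqref{GN} with $j=2$ and Gronwall's inequality again, so is $\|u\|_{H^2}$, and Lemma \ref{lem:LWP} gives $T=\infty$.
\end{proof}

\section{The B\"acklund Map}\label{sec:B}

\subsection{Removing an Eigenvalue}

Let $\psi\in\calS$ have an eigenvalue $\lam$, written as in \eqref{lam}, with eigenfunction $f$. Define
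$$n=\frac{|f_1|^2-|f_2|^2}{|f|^2},\qquad s=\frac{f_1\bar f_2}{|f|^2},\qquad \Delta=|\zeta|(n\cos\theta+i\sin\theta).$$
Then $n^2+4|s|^2=1$, $n\to\pm1$ as $x\to\pm\infty$, and $s\in\calS$.

\begin{definition}
The \emph{B\"acklund transform} of the pair $(\psi,\lam)$ is the function $w\in\calS$ determined by
\begin{equation}\label{w}
\Delta w=\bar\Delta\psi+2\kappa s .
\end{equation}
\end{definition}

Up to the change of gauge, this is the transformation of \cite{PSS17,BP22}. We verify the following identities in Appendix \ref{app:darboux}.

\begin{lemma}\label{lem:alg}
\emph{(i)} The function $\tilde f=|\Delta|^{-1}|f|^{-2}(\bar f_2,\bar f_1)^T$ solves $\tilde f'=U_w(\zeta)\tilde f$.

\emph{(ii)} The matrix
$$G(\eta)=\frac1{|\Delta|}\begin{pmatrix}\bar\Delta\eta^2-|\zeta|^2\Delta&i\kappa s\eta\\ -i\kappa\bar s\eta&\Delta\eta^2-|\zeta|^2\bar\Delta\end{pmatrix}$$
satisfies $G'+GU_\psi=U_wG$ and $\det G=(\eta^2-\zeta^2)(\eta^2-\bar\zeta^2)$.

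\emph{(iii)} With $\vartheta=\arg\Delta\in(0,\pi)$ and $\Xi=2\Imag\big[(\kappa\bar s\psi-\Lam\bar\Delta)/\Delta\big]$,
\begin{equation}\label{dens}
|w|^2-|\psi|^2=4\vartheta',\qquad p(w)-p(\psi)=\Xi'.
\end{equation}
Moreover,
\begin{equation}\label{shift}
M(w)=M(\psi)-4\pi+8\theta,\qquad H_l(w)=H_l(\psi)+\frac4l\Imag\lam^l\quad(l\ge1).
\end{equation}

\emph{(iv)} If $\psi$ solves \eqref{CLL}, then so does $w$.

\emph{(v)} The soliton
$$S_\lam(x)=\frac{2i\kappa e^{ikx}}{\zeta e^{-\kappa x}-\bar\zeta e^{\kappa x}}$$
has eigenvalue $\lam$, and its B\"acklund transform is zero.
\end{lemma}

\subsection{Estimates Near the Continuous Spectrum}

\begin{definition}
A pair $(\psi,\lam)$ is \emph{tame} if $\theta\le\pi/8$, $M(w)\le1$, and $\|w\|_\infty\le\Real\zeta$.
\end{definition}

This property is invariant under scaling. If $\zeta$ is a simple zero of $a$, then $\lam$, $x_*$, and $w\in\calS$ are continuously differentiable along $C^1$ curves of potentials in $\calS$. Their derivatives are real-linear in the tangent vector. This follows from the Volterra equations for $g^\pm$ and the implicit function theorem. A dot will denote the derivative in a direction $h\in\calS$.

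\begin{proposition}\label{prop:B}
There is an absolute constant $K\ge1$ with the following property. Let $(\psi,\lam)$ be tame, with $1/2\le\Lam\le2$. Then $\zeta$ is a simple zero of $a$. The function $n$ has exactly one zero $x_0$, this zero is simple, and $|x_*-x_0|\le K\theta^{-K}$. For every $h\in\calS$,
\begin{equation}\label{B1}
|\dot\lam|+|\dot x_*|+\|\dot w\|_2\le K\theta^{-K}\|h\|_2 .
\end{equation}
Suppose that $\chi\in C_0^\infty(\R)$ is real-valued with $\chi(x_0)=1$, and let $M_\chi=\int\chi|\psi|^2$ and $P_\chi=\int\chi\,p(\psi)$. Then
\begin{equation}\label{B2}
|8\dot\theta+\dot M_\chi|+|4\dot\kappa+\dot P_\chi|\le K\theta^{-K}\big(\|\chi w\|_2+\|\chi w_x\|_2+\|\chi'\|_2\big)\|h\|_2 .
\end{equation}
\end{proposition}

The point of \eqref{B2} is that the error involves only the part of $w$ which lies near the soliton.

\begin{proof}
Write $A\lessapprox B$ if $A\le C\theta^{-C}B$. In this proof all constants are absolute. We have $\kappa=4\Real\zeta\,\Imag\zeta$, which is comparable to $\theta$, and $\Imag\zeta\le|\Delta|\le|\zeta|$. By \eqref{w} and \eqref{shift},
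\begin{equation}\label{elem}
\|\psi\|_\infty+\|\psi\|_2\le C,\qquad\|s\|_2\lessapprox1,\qquad |G(\zeta)|\le C .
\end{equation}

\textbf{(1) Decay of the eigenfunction.} For a nonzero solution $g$ of $g'=U_w(\zeta)g$, let $Z_g=|g_2|^2-|g_1|^2$. Since $|w|\le\Real\zeta$,
\begin{equation}\label{mono}
Z_g'=\kappa|g|^2+4\Imag\zeta\,\Imag(w\bar g_1g_2)\ge\frac\kappa2|g|^2\ge\frac\kappa2|Z_g| .
\end{equation}
As $\log|g|$ is uniformly Lipschitz, it follows that
\begin{equation}\label{mono2}
\pm\big(Z_g(x\pm1)-Z_g(x)\big)\ge c\theta|g(x)|^2 .
\end{equation}
For $g=\tilde f$ we have $Z_g=n|\tilde f|^2$. Hence $n$ has a single zero $x_0$, which is simple, and $|n-\sgn(x-x_0)|\le4|s|^2$. If $x\ge x_0$ and $y\ge x+1$, then \eqref{mono} and \eqref{mono2} give
$$|\tilde f(y)|^2\ge Z_{\tilde f}(y)\ge e^{\kappa(y-x-1)/2}Z_{\tilde f}(x+1)\ge c\theta e^{\kappa(y-x)/2}|\tilde f(x)|^2 .$$
The resulting inequality is clear for $x\le y\le x+1$, and the same argument applies to the left of $x_0$. Since $|f|\,|\tilde f|=1/|\Delta|$, we conclude that
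\begin{equation}\label{decay}
|f(y)|^2\lessapprox e^{-\kappa|x-y|/2}|f(x)|^2\qquad\text{if }x_0\le x\le y\ \text{ or }\ y\le x\le x_0 .
\end{equation}

\textbf{(2) Simplicity of the eigenvalue.} Let $g^\pm$ be the Jost solutions of $w$. At $\eta=\zeta$, \eqref{mono} and \eqref{mono2} show that $Z_{g^+}\le0$ and $Z_{g^-}\ge c\theta|g^-|^2$. Therefore
\begin{equation}\label{detg}
|\det(g^+,g^-)|\ge|g_1^+|\,\big(|g_2^-|-|g_1^-|\big)\ge c\theta|g^+|\,|g^-| .
\end{equation}
Let $\adj G$ be the adjugate of $G$. By Lemma \ref{lem:alg}(ii), the functions $f^\pm=(\adj G)g^\pm$ solve the spectral problem for $\psi$ and decay at $\pm\infty$. They are thus analytic multiples of the Jost solutions of $\psi$. Also,
$$\det(f^+,f^-)=(\eta^2-\zeta^2)(\eta^2-\bar\zeta^2)\det(g^+,g^-).$$
By \eqref{detg} this function has a simple zero at $\zeta$, and hence so does $a$.

At $\eta=\zeta$ we have $f^\pm=c_\pm f$, where $|c_\pm f|\le C|g^\pm|$ by \eqref{elem}. Let
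$$q=\det(f,\partial_\eta U_\psi(\zeta)f)=-4i\zeta f_1f_2+\bar\psi f_1^2-\psi f_2^2 .$$
Then $\det(f,\partial_\eta f^\pm)'=c_\pm q$. Integrating from $\pm\infty$, we find that $\partial_\eta\det(f^+,f^-)=c_+c_-\int q\,dx$ at $\eta=\zeta$. Evaluating \eqref{detg} at $x_0$ now gives
\begin{equation}\label{den}
\Big|\int q\,dx\Big|\ge c\theta^2|f(x_0)|^2 .
\end{equation}

\textbf{(3) Variation of the eigenfunction.} Choose $f$ to depend differentiably on $\psi$, and let $W=\det(f,\dot f)$. This function vanishes at $\pm\infty$ and satisfies
$$W'=\det(f,\dot Uf)=\dot\zeta q+O(|h|\,|f|^2),\qquad |q|\le C(|s|+|\psi|)|f|^2 .$$
Integrating over $\R$ and using \eqref{decay} and \eqref{den}, we obtain $|\dot\zeta|\lessapprox\|h\|_2$. Next we integrate from $+\infty$ when $x\ge x_0$, and from $-\infty$ when $x\le x_0$. By \eqref{decay},
$$\frac{|W(x)|}{|f(x)|^2}\lessapprox\int e^{-\kappa|x-y|/2}\big(|\dot\zeta|(|s|+|\psi|)+|h|\big)(y)\,dy .$$
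By Young's inequality the left-hand side has $L^2$ norm $\lessapprox\|h\|_2$. Since
$$\dot n=-4|f|^{-4}\Real(\bar f_1\bar f_2W),\qquad \dot s=|f|^{-4}(f_1^2\bar W-\bar f_2^2W),$$
and in particular $|\dot n|\le4|s|\,|W|/|f|^2$, we conclude that
\begin{equation}\label{ns}
|\dot\zeta|+\|\dot n\|_1+\|\dot n\|_2+\|\dot s\|_2\lessapprox\|h\|_2 .
\end{equation}

\textbf{(4) Variation of the position.} We have $(\log|f|^2)'=-\kappa n+4\Real\zeta\,\Real(\psi\bar s)$. Adding $\kappa\sgn(x-y)$ and integrating in $x$ gives, for any fixed $y$,
$$x_*-y=\frac12\int\big(\sgn(x-y)-n\big)dx+\frac{2\Real\zeta}{\kappa}\int\Real(\psi\bar s)\,dx .$$
With $y=x_0$, this and \eqref{elem} give $|x_*-x_0|\lessapprox1$. Differentiating with $y$ fixed and using \eqref{ns} gives $|\dot x_*|\lessapprox\|h\|_2$.

\textbf{(5) Variation of $w$ and of the densities.} Each of $w$, $\vartheta$, $\Xi$ is a function $\Phi(\zeta,n,s,\psi)$ whose derivatives of order at most two are $\lessapprox1$. The respective values at $(\zeta,\pm1,0,0)$ are $0$, $\frac\pi2\pm(\theta-\frac\pi2)$, and $\pm2\kappa$. On $\pm(x-x_0)>0$, the point $(n,s,\psi)$ is within $C(|s|+|\psi|)$ of $(\pm1,0,0)$. The chain rule, \eqref{elem}, and \eqref{ns} therefore give
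$$\|\dot w\|_2+\|\dot\vartheta-\dot\theta\sgn(x-x_0)\|_2+\|\dot\Xi-2\dot\kappa\sgn(x-x_0)\|_2\lessapprox\|h\|_2 .$$
This completes the proof of \eqref{B1}. By \eqref{dens},
\begin{equation}\label{locmass}
M_\chi=\int\chi|w|^2+4\int\chi'\vartheta,\qquad P_\chi=\int\chi\,p(w)+\int\chi'\,\Xi .
\end{equation}
We differentiate these identities and use $\int\chi'\sgn(x-x_0)\,dx=-2$. The terms containing $w$ contribute $2\langle\chi w,\dot w\rangle$ and $2\langle\chi Dw,\dot w\rangle-\Imag\int\chi'\bar w\dot w$. Estimate \eqref{B2} follows from the Cauchy--Schwarz inequality.
\end{proof}

\begin{lemma}\label{lem:Q}
For $l\ge1$ we have $H_l(Q)=0$ and $dH_l(Q)=(1-l)\,dH_0(Q)+l\,dH_1(Q)$. Consequently
\begin{equation}\label{dHQ}
dH_l^\nu(Q_\nu)[\Gamma_\infty Q_\nu]=\sfm(1-l\beta).
\end{equation}
\end{lemma}

\begin{proof}
As $\lam\to1$, $S_\lam\to Q$ in every Sobolev space, since each derivative of $S_\lam$ converges pointwise and is uniformly $O(\jx^{-1})$. Thus \eqref{shift} gives $H_l(Q)=0$. The pair $(S_\lam,\lam)$ is tame and has $w=0$. Differentiating \eqref{shift}, we find $dH_l(S_\lam)[h]=-4\Imag(\lam^{l-1}\dot\lam)$ for all $l\ge0$. Write $\lam^l=A+B\lam$ with $A$ and $B$ real. Then $dH_l=A\,dH_0+B\,dH_1$ at $S_\lam$, and $(A,B)\to(1-l,l)$ as $\lam\to1$. Finally, $p(\calG_\nu u)=p(u)+\nu|u|^4$, so $\sfm$ and $\sfp$ are the derivatives of $H_0^\nu$ and $H_1^\nu$ at $Q_\nu$ in the direction $\Gamma_\infty Q_\nu$. The chain rule gives \eqref{dHQ}.
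\end{proof}

\section{The Blow-up Profile}\label{sec:profile}

From now on we assume \eqref{hyp}. Let $\alpha$ be as in Lemma \ref{lem:H}. The constant $\bar\theta\in(0,\alpha/8]$ will be decreased finitely many times, depending only on $\nu$ and $\Gamma$. No other constant depends on it.

\begin{definition}
We denote by $\calT$ the set of pairs $(\psi,\lam)$, with $\psi\in\calS$ and $\lam$ an eigenvalue of $\psi$, such that
$$M(\psi)\le4\pi+2\alpha,\qquad\theta\le\bar\theta,\qquad Y:=-H_{2j}(\psi)\ge1 .$$
\end{definition}

For such a pair, \eqref{shift} and Lemma \ref{lem:H}(i) give the basic inequalities
\begin{equation}\label{key}
M(w)\le3\alpha,\qquad Y+\tfrac12\|D^jw\|_2^2\le8\theta\Lam^{2j}.
\end{equation}
In particular,
\begin{equation}\label{key2}
\Lam^{-1}\le(8\theta)^{1/(2j)},\qquad\|w\|_\infty\le C\theta^{1/(4j)}\Lam^{1/2}.
\end{equation}
Thus every negative power of $\Lam$ is $O(\theta^\epsilon)$. Moreover, if $\bar\theta$ is small, every pair in $\calT$ is tame, so the point $x_0$ is defined. With $u=\calG_\nu^{-1}\psi$, we set
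$$u^\sharp(x)=e^{-i\varphi}\Lam^{-1/2}u(x_0+x/\Lam).$$

\begin{proposition}\label{prop:profile}
Let $(\psi,\lam)\in\calT$. The phase $\varphi$ can be chosen so that $r=u^\sharp-Q_\nu$ satisfies
\begin{equation}\label{r}
\|D^jr\|_2+\|\jx^{-1/4}r\|_2+\big|\,\|r\|_2^2-M(w)\big|\le C\theta^\epsilon .
\end{equation}
\end{proposition}

\begin{proof}
We rescale and translate so that $\Lam=1$ and $x_0=0$. We first treat $\nu=0$, that is, $u=\psi$.

\textbf{(1) The core.} Let $\varrho=\theta^{1/(4j)}$ and $\ell=\varrho^{-1/4}$, and normalize $f$ so that $|\tilde f(0)|=1$. The components of $\tilde f(0)$ have equal modulus. By \eqref{key2}, $U_w(\zeta)=\frac i2\sigma+O(\varrho)$, so that $\tilde f(x)=e^{ix\sigma/2}\tilde f(0)+O(\ell\varrho)$ for $|x|\le\ell$. The identity in \eqref{mono} then gives $n=\kappa x(1+O(\ell\varrho))$. Since $s=\tilde f_1\overline{\tilde f_2}/|\tilde f|^2$, we have on this interval
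$$s=s(0)e^{ix}+O(\ell\varrho),\qquad |s(0)|=\frac12,\qquad \Delta=\frac{\kappa(2x+i)}{2\sqrt2}\big(1+O(\ell\varrho)\big).$$
Solving \eqref{w} for $\psi$ gives $\psi=e^{i\varphi}Q+O(\ell\varrho)$ for $|x|\le\ell$, with $e^{i\varphi}=-2is(0)$. We may assume $\varphi=0$. Then $\|r\|_{L^2(-\ell,\ell)}\le C\varrho^{5/8}$. As $r$ is bounded in $L^2$, this bounds the second term in \eqref{r}. The third is bounded by \eqref{shift}, because $\|r\|_2^2=M(\psi)-4\pi-2\langle r,Q\rangle$ and $\jx^{1/4}Q\in L^2$. In particular, $M(r)\le4\alpha$.

\textbf{(2) Derivatives.} By \eqref{GN}, \eqref{elem}, and the inequality $H_{2j}(\psi)<0$, the function $\psi$ is bounded in $H^j$. Interpolation gives $\|r\|_{H^{j-1}(-\ell,\ell)}\le C\theta^\epsilon$. Expand $H_{2j}(Q+r)$ and consider a term containing both $Q$ and $r$. It has a factor $r$ with fewer than $j$ derivatives, after one more integration by parts if it is linear in $r$. Its integral over $|x|\le\ell$ is therefore $O(\theta^\epsilon)$. The same holds over $|x|\ge\ell$, since $Q$ and its derivatives are $O(\jx^{-1})$. By Lemmas \ref{lem:H}(i) and \ref{lem:Q},
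$$\tfrac12\|D^jr\|_2^2\le H_{2j}(r)=H_{2j}(\psi)-H_{2j}(Q)+O(\theta^\epsilon)\le C\theta^\epsilon .$$

\textbf{(3) Change of gauge.} Up to a constant phase,
$$D^lu=e^{-i\nu\int_0^x|\psi|^2}(D-\nu|\psi|^2)^l\psi,$$
and similarly for $Q_\nu$. By Step 2 and interpolation, $(D-\nu|\psi|^2)^j\psi$ is within $O(\theta^\epsilon)$ in $L^2$ of $(D-\nu|Q|^2)^jQ$, which is $O(\jx^{-1})$. By Step 1, the two exponential factors differ by $O(\theta^\epsilon)$ on $|x|\le\ell$. This gives the first two bounds in \eqref{r}, and the third follows as before.
\end{proof}

Let $\Gamma_\Lam=\Gamma(\Lam D)$. The symbol of $\Gamma_\Lam-\Gamma_\infty$ has $L^4$ norm at most $C\Lam^{-1/4}$. Hence, if $\Phi$ is a fixed function with $|\Phi|\le C\jx^{-1}$, the H\"older and Hausdorff--Young inequalities give $\|(\Gamma_\Lam-\Gamma_\infty)\Phi\|_2\le C\Lam^{-1/4}$. Also $\jx^{1/4}\Gamma_\infty\Phi\in L^2$, because the Hilbert transform is bounded on $L^2(\jx^{1/2}dx)$. Together with \eqref{r} and the self-adjointness of $\Gamma_\Lam$, these facts give
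\begin{equation}\label{Gam}
\langle\Phi,\Gamma_\Lam u^\sharp\rangle=\langle\Phi,\Gamma_\infty Q_\nu\rangle+O(\theta^\epsilon),\qquad
\|D^j(\Gamma_\Lam u^\sharp-\Gamma_\infty Q_\nu)\|_2\le C\theta^\epsilon .
\end{equation}

\begin{corollary}\label{cor:H}
Let $\psi$ be a Schwartz solution of \eqref{drivenCLL}. At any time when $(\psi,\lam)\in\calT$ for some $\lam$,
\begin{equation}\label{Hlaw}
-\frac{d}{dt}H_l(\psi)=\big(\sfm(l\beta-1)+O(\theta^\epsilon)\big)\Lam^l,\qquad2\le l\le2j .
\end{equation}
\end{corollary}

\begin{proof}
By \eqref{dH} and scaling, the derivative of $H_l(\psi)$ is $\Lam^l\,dH_l^\nu(u^\sharp)[\Gamma_\Lam u^\sharp]$. Now apply Lemma \ref{lem:H}(ii), \eqref{r}, \eqref{Gam}, and \eqref{dHQ}.
\end{proof}

\section{Motion of the Eigenvalue}\label{sec:avg}

In this section we justify \eqref{formal} when $\theta$ is not too small. Let $\delta_0=1/(100K)$, where $K$ is the absolute constant of Proposition \ref{prop:B}.

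\begin{proposition}\label{prop:avg}
Let $\psi$ be a Schwartz solution of \eqref{drivenCLL}, and let $\lam(t)$ be continuous with $(\psi(t),\lam(t))\in\calT$ for $0\le t<T_*$. Suppose that $t_0<T_*$ and $\theta(t_0)\ge N^{-\delta_0}$, where $N=\Lam(t_0)$. Set $t_1=t_0+N^{-3/2}$.

\emph{(i)} For $t_0\le t\le t_1$ with $t<T_*$,
$$\Big|\frac{\lam(t)}{\lam(t_0)}-1\Big|\le N^{-1},\qquad\Big|\frac{dx_*}{dt}-2k\Big|+|x_*-x_0|\le1 .$$

\emph{(ii)} If $t_1<T_*$, then
\begin{align}
8\big(\theta(t_0)-\theta(t_1)\big)&=\big(\sfm+O(\theta(t_0)^\epsilon)\big)(t_1-t_0),\label{law1}\\
\log\frac{\Lam(t_1)}{\Lam(t_0)}&=\big(\beta+O(\theta(t_0)^\epsilon)\big)\log\frac{\theta(t_0)}{\theta(t_1)} .\label{law2}
\end{align}
\end{proposition}

\begin{proof}
Replace $\psi$ by $N^{-1/2}\psi(x/N,t_0+t/N^2)$. Then $\Lam(0)=1$, and the time interval becomes $[0,\tau]$ with $\tau=N^{1/2}$. The multiplier becomes $N^{-2}\Gamma_N$, so that $\|F\|_2\le CN^{-2}$. By \eqref{key2}, $N$ is as large as we wish if $\bar\theta$ is small.

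\textbf{(1) Rough bounds.} Each time derivative is the sum of the derivatives in the directions $X(\psi)$ and $F$. The first is given by \eqref{free} and Lemma \ref{lem:alg}(iv), and the second is estimated by Proposition \ref{prop:B}. As long as $|\lam(t)-\lam(0)|\le N^{-1}$, $\theta$ is within a factor $2$ of $\theta(0)$, and $K\theta^{-K}\le CN^{1/100}$. Hence
\begin{equation}\label{rough}
\Big|\frac{d\lam}{dt}\Big|+\Big|\frac{dx_*}{dt}-2k\Big|+\|w_t-X(w)\|_2\le CN^{-2+1/100},\qquad|x_*-x_0|\le CN^{1/100}.
\end{equation}
Integration gives $|\lam(t)-\lam(0)|\le CN^{-3/2+1/100}$. By continuity these bounds hold on the whole interval. Undoing the scaling proves (i).

For (ii), let $k_0=k(0)$, $L=N^{1/6}$, and $y=x-x_*(0)-2k_0t$. By \eqref{rough}, the point $x_0(t)$ stays in the region $|y|\le CN^{1/100}\le L/2$.

\textbf{(2) Local decay of $w$.} Let $v=e^{-ik_0x}w$, so that $p(v)=p(w)-k_0|w|^2$, and consider the Morawetz functional
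$$I(t)=\int L\tanh(y/L)\,p(v)\,dx .$$
By \eqref{key}, $w$ is bounded in $H^1$, so $|I|\le CL$. From \eqref{local} and \eqref{rough},
$$\frac{dI}{dt}=\int\sech^2(y/L)\Big(2|v_x|^2+|w|^2p(v)+\frac{k_0}2|w|^4\Big)dx+O\big(L^{-2}+LN^{-2+1/100}\big).$$
Tameness gives $|w|^2\le k_0$, and hence $|w|^2|p(v)|\le|v_x|^2+\frac{k_0}4|w|^4$. Since $\tau=L^3$, integration in time yields
$$\frac1\tau\int_0^\tau\int_{|y|\le2L}\big(|v_x|^2+|w|^4\big)\,dx\,dt\le CL^{-2}.$$
Let $\mathsf e(t)$ be the $H^1$ norm of $w(t)$ on $|y|\le2L$. By H\"older's inequality in space and time,
\begin{equation}\label{locdecay}
\frac1\tau\int_0^\tau\mathsf e(t)\,dt\le CL^{-1/4}=CN^{-1/24}.
\end{equation}

\textbf{(3) The balance of mass and momentum.} Let $\chi=\chi_0(y/L)$, where $\chi_0$ is smooth, even, nonincreasing on $[0,\infty)$, equal to $1$ on $[-1,1]$, and supported in $[-2,2]$. At a fixed time, the derivatives of $M_\chi$ and $P_\chi$ in the direction $F$ satisfy
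$$N^2\dot M_\chi=2\langle\chi u,\Gamma_Nu\rangle,\qquad N^2\dot P_\chi=2\big\langle\chi(Du+2\nu|u|^2u),\Gamma_Nu\big\rangle+O(L^{-1}).$$
We evaluate these in the variables of Proposition \ref{prop:profile}, which differ from the present ones by a translation and a dilation by $1+O(N^{-1})$. We keep the name $\chi$ for the cutoff.

Since $0<\vartheta<\pi$, \eqref{locmass} gives $M_\chi\le4\pi+\mathsf e^2$. Also $\int(1-\chi)|Q|^2\le C/L$. Expanding $M_\chi=\int\chi|Q_\nu+r|^2$ and using \eqref{r}, we find $\int\chi|r|^2\le\mathsf e^2+C\theta^\epsilon$. By \eqref{r} and interpolation, $\|Dr\|_2+\|r\|_\infty\le C\theta^\epsilon$. It follows that
$$\|\chi u^\sharp-Q_\nu\|_2+\big\|\chi(Du^\sharp+2\nu|u^\sharp|^2u^\sharp)-(DQ_\nu+2\nu|Q|^2Q_\nu)\big\|_2\le C(\mathsf e+\theta^\epsilon).$$
By \eqref{Gam} and \eqref{mp}, $N^2\dot M_\chi$ and $N^2\dot P_\chi$ are therefore within $C(\mathsf e+\theta^\epsilon)$ of $\sfm$ and $\sfp$. Estimate \eqref{B2} now gives
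$$\Big|8N^2\frac{d\theta}{dt}+\sfm\Big|+\Big|4N^2\frac{d\kappa}{dt}+\sfp\Big|\le C\theta^\epsilon+CN^{1/100}\big(\mathsf e(t)+L^{-1/2}\big).$$
By \eqref{locdecay}, the time average of the right-hand side is $O(\theta^\epsilon)$. In the original variables we obtain \eqref{law1}, together with
$$4\big(\kappa(t_0)-\kappa(t_1)\big)=\big(\sfp+O(\theta^\epsilon)\big)N(t_1-t_0).$$
Here $\kappa=\Lam\sin2\theta$ and $(t_1-t_0)/\theta(t_0)\le N^{-1}$. Thus $\log\theta$ and $\log\sin2\theta$ decrease by $(\sfm+O(\theta^\epsilon))(t_1-t_0)/(8\theta)$, while $\log\kappa$ decreases by $(\sfp+O(\theta^\epsilon))(t_1-t_0)/(8\theta)$. Subtracting gives \eqref{law2}.
\end{proof}

\section{Blow-up Solutions}\label{sec:blowup}

\subsection{A Criterion for Blow-up}

Let $\delta=\min\{\delta_0/2,\,1/(2\beta)\}$.

\begin{theorem}\label{thm:crit}
There is a constant $Y_*>1$, depending only on $\nu$ and $\Gamma$, with the following property. Suppose that $\psi_0\in\calS$ has an eigenvalue with $\theta\le\Lam^{-\delta}$ and $\theta<\bar\theta$, and that
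$$M(\psi_0)\le4\pi+\alpha,\qquad Y_0=-H_{2j}(\psi_0)\ge Y_* .$$
Then the solution of \eqref{drivenCLL} has $T\le CY_0^{-\delta/(2j)}$. The eigenvalue extends continuously to $[0,T)$, the pair $(\psi(t),\lam(t))$ remains in $\calT$, and
\begin{equation}\label{trap}
\theta\le2\Lam^{-\delta}\le2Y^{-\delta/(2j)},\qquad\Lam\ge c(T-t)^{-1/2}.
\end{equation}
\end{theorem}

\begin{proof}
The initial pair satisfies the inequalities defining $\calT$ strictly, and its eigenvalue is simple. Let $[0,T_*)\subset[0,T)$ be the maximal interval on which the eigenvalue extends continuously with the pair in $\calT$.

\textbf{(1) An invariant region.} We claim that $\theta\Lam^\delta\le2$ on $[0,T_*)$. Suppose that this fails at a time $t'$, and let $t_0$ be the last time before $t'$ at which $\theta\Lam^\delta=1$. Since $\delta<\delta_0$, Proposition \ref{prop:avg} applies at $t_0$. By part (i), $\theta\Lam^\delta<2$ up to time $t_1$, so that $t_1<t'$. By \eqref{law1}, $\theta(t_1)<\theta(t_0)$. By \eqref{law2} and $\delta\beta\le1/2$, it follows that $\theta\Lam^\delta<1$ at $t_1$. This contradicts the choice of $t_0$. Since $Y\le\Lam^{2j}$ by \eqref{key}, the first part of \eqref{trap} holds on $[0,T_*)$.

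\textbf{(2) A differential inequality.} Because $2j\beta>1$, \eqref{Hlaw}, \eqref{key}, and Step 1 give
$$\frac{dY}{dt}\ge c\Lam^{2j}\ge\frac{cY}{8\theta}\ge\frac{c}{16}\,Y^{1+\delta/(2j)} .$$
Hence $Y$ increases and $T_*\le CY_0^{-\delta/(2j)}$. We also have $M(t)\le e^{2\|\Gamma\|_\infty t}M(0)$. If $Y_*$ is large, it follows that $M\le4\pi+3\alpha/2$, $\theta\le\bar\theta/2$, and $Y\ge2$ on $[0,T_*)$.

\textbf{(3) Persistence of the eigenvalue.} Suppose that $T_*<T$. By \eqref{r}, $\Lam$ is comparable to $\|\psi_x\|_2$, so it stays bounded as $t\to T_*$. Also $\Lam\ge1$. The limit points of $\zeta(t)$ form a connected set of zeros of the function $a$ associated with $\psi(T_*)$. By \eqref{a1} none of them is real, so by analyticity the set is a single point. The limiting pair satisfies the inequalities defining $\calT$ strictly. Its eigenvalue is simple, so it can be continued beyond $T_*$. This contradiction shows that $T_*=T$.

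Finally, by \eqref{r} the solution rescaled by $\Lam(t)$ is bounded in $H^2$ at time $t$. It solves \eqref{drivenCLL} with multiplier $\Lam^{-2}\Gamma_\Lam$. Lemma \ref{lem:LWP} gives $\Lam^2(T-t)\ge c$.
\end{proof}

\subsection{Rate and Location}

In this subsection $\psi$ is a solution as in Theorem \ref{thm:crit}, and constants may depend on it. By \eqref{trap}, $\Lam\to\infty$ and $\theta\to0$ as $t\to T$.

\begin{lemma}\label{lem:lower}
We have $\Lam(t)\ge c(T-t)^{-\beta}$.
\end{lemma}

\begin{proof}
For $\beta\le1/2$ this follows from \eqref{trap}. Let $\beta>1/2$, so that $j=2$. For $l=2,3,4$, set $y_l=-H_l(\psi)$ and $c_l=\sfm(l\beta-1)>0$. Since $k=\Lam\cos2\theta$, \eqref{Hlaw} reads
$$\frac{dy_l}{dt}=\big(c_l+O(\theta^\epsilon)\big)k^l .$$
By \eqref{trap}, each $y_l$ tends to infinity. We work near $T$, where all three are positive and increasing, and use $\tau=\log y_2$ as the independent variable. Since $y_2\le Cy_4$, \eqref{trap} shows that $\theta^\epsilon$ is integrable in $\tau$.

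We apply Lemma \ref{lem:H}(iii) to $w$ and use \eqref{shift}. Since
$$\Imag\Big(\frac{\lam^4}4-\frac{2k\lam^3}3+\frac{k^2\lam^2}2\Big)=-\frac{k\kappa^3}3<0,$$
we obtain $y_4-2ky_3+k^2y_2\le0$. In terms of $z=ky_2/y_3$ and $q=y_2y_4/y_3^2$, this says that $q\le2z-z^2$. Thus $q\le1$ and $q/2\le z\le2$. We compute
$$c_2\frac{d\log q}{d\tau}=c_2-2c_3z+\big(c_4+O(\theta^\epsilon)\big)\frac{z^2}q+O(\theta^\epsilon).$$
The right-hand side is positive when $q$ is small. Hence $q$ and $z$ are bounded below, and $k$ is comparable to $y_3/y_2$. Using $z^2/q\ge2z-1$, we also find
$$c_2\frac{d\log q}{d\tau}\ge2\sfm\beta(z-1)-C\theta^\epsilon .$$
As $\log q$ is bounded, the integrals of $z-1$ over $\tau$-intervals are uniformly bounded above. Now
$$\frac{d}{d\tau}\log\frac{y_3}{y_2}=\frac{\beta}{2\beta-1}+\frac{c_3}{c_2}(z-1)+O(\theta^\epsilon),$$
and therefore
$$\frac{k(t')}{k(t)}\le C\Big(\frac{y_2(t')}{y_2(t)}\Big)^{\beta/(2\beta-1)},\qquad t\le t'<T .$$
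Fixing $t$ shows that $y_2\ge ck^{2-1/\beta}$ near $T$. The same inequality shows that, starting from any time $t$, $k$ stays below $Ck(t)$ until $y_2$ has doubled. This takes time at least $cy_2(t)/k(t)^2$. Hence $T-t\ge ck(t)^{-1/\beta}$.
\end{proof}

\begin{lemma}\label{lem:escape}
If $\beta\ge1$, then $x_0(t)\to+\infty$ as $t\to T$.
\end{lemma}

\begin{proof}
Let $\chi_0\in C_0^\infty(\R)$ satisfy $\chi_0(x)=x$ for $|x|\le4$ and $|\chi_0|\le5$. For $t_0$ near $T$, let $\chi=\chi_0(x-x_0(t_0))$. Below, $o(1)$ refers to the limit $t_0\to T$, uniformly in $t\in[t_0,T)$.

Let $J=2p+\frac12|\psi|^4$ be the mass current. By Proposition \ref{prop:profile} with $\nu=0$, the rescaled current converges in $L^1$ to that of $Q$, whose integral is $8\pi$. By \eqref{local},
$$\frac{d}{dt}\int\chi|\psi|^2=\int\chi'J+2\langle\chi u,\Gamma(D)u\rangle=\big(8\pi\chi'(x_0(t))+o(1)\big)\Lam .$$
By \eqref{key} and \eqref{r}, $\big|\int\chi|\psi|^2-4\pi\chi(x_0(t))\big|\le15\alpha+o(1)$. The function $x_0$ is continuous, being a simple zero of $n$. Since $\alpha\le1/10$, a continuity argument gives
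$$\Big|x_0(t)-x_0(t_0)-2\int_{t_0}^t\Lam\Big|\le\frac12\qquad\text{as long as }\int_{t_0}^t\Lam\le1 .$$
By Lemma \ref{lem:lower}, $\int^T\Lam\,dt=\infty$. We may therefore divide $[t_0,T)$ into infinitely many intervals on which $\int\Lam=1$. On each one $x_0$ advances by at least $3/2$ and never falls more than $1/2$ below its starting value.
\end{proof}

\begin{lemma}\label{lem:rate}
Let $\beta>\beta_0:=2/\delta_0$, and suppose that $\theta\ge\Lam^{-\delta_0}$ at $t=0$. Then the asymptotics of Theorem \ref{thm:main}(iii) hold.
\end{lemma}

\begin{proof}
Let $t_0=0$ and $t_{m+1}=t_m+\Lam(t_m)^{-3/2}$, and write $\theta_m=\theta(t_m)$. Suppose that $t_m<T$ and that $\theta\Lam^{\delta_0}\ge1$ at $t_m$. By Proposition \ref{prop:avg}(i), $\Lam$ stays bounded on $[t_m,t_{m+1}]\cap[0,T)$, so that $t_{m+1}<T$. By \eqref{law1}, \eqref{law2}, and $\delta_0\beta>2$, $\theta$ decreases and $\theta\Lam^{\delta_0}$ increases from $t_m$ to $t_{m+1}$. By induction the proposition applies at every $t_m$. Since $\Lam$ is bounded on compact subsets of $[0,T)$, we have $t_m\to T$.

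The sequence $\theta_m$ decreases to zero, and $\theta_{m+1}/\theta_m\to1$. Summing \eqref{law1} gives $8\theta_m\sim\sfm(T-t_m)$. The series $\sum\theta_m^\epsilon\log(\theta_m/\theta_{m+1})$ converges by comparison with $\int_0^1\theta^{\epsilon-1}d\theta$. Summing \eqref{law2} therefore shows that $\Lam(t_m)\theta_m^\beta$ has a finite positive limit. The relative variations of $\Lam$ and of $T-t$ on $[t_m,t_{m+1}]$ tend to zero, so $\Lam(t)\sim C_0(T-t)^{-\beta}$. Finally, Proposition \ref{prop:avg}(i) gives $x_0(t)=2\int_0^tk+O(1)$, and $k\sim\Lam$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Fix $\delta'\in(\delta,\delta_0)$ and consider the soliton $S_\lam$ with $\theta=\Lam^{-\delta'}$. By \eqref{shift}, its mass is less than $4\pi$ and $Y\sim8\Lam^{2j-\delta'}$ as $\Lam\to\infty$. For large $\Lam$, it satisfies the hypotheses of Theorem \ref{thm:crit} and the initial condition of Lemma \ref{lem:rate}, all with strict inequalities.

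The same is true of every Schwartz function $\psi_0$ in a sufficiently small $H^j$ ball $\mathcal B$ centered at $S_\lam$. Indeed, follow the eigenvalue along the segment from $S_\lam$ to $\psi_0$. As long as it remains in a small fixed disc about $\lam$, the pair lies in $\calT$. By Proposition \ref{prop:B} the eigenvalue is then simple and moves with speed at most $C(\lam)\|\psi_0-S_\lam\|_2$. If $\mathcal B$ is small, it cannot leave the disc.

Let $\calO=\calG_\nu^{-1}\mathcal B$. Schwartz data in $\calO$ have $T\le T_0$, where $T_0$ is as small as we wish if the initial soliton is narrow enough. We choose it so that $4\pi e^{2\|\Gamma\|_\infty T_0}\le4\pi+\varepsilon$, which gives the bound on the mass. The decomposition of $u$ follows from Proposition \ref{prop:profile}, \eqref{shift}, and interpolation. Statements (i)--(iii) are Lemmas \ref{lem:lower}--\ref{lem:rate}.

For general data in $\calO$, approximation by Schwartz data and Lemma \ref{lem:LWP} show that $T\le T_0$. By \eqref{r}, the approximating solutions satisfy $\|u(t)\|_{H^j}\le C\|u_x(t)\|_2^j$ with a uniform constant, and this inequality passes to the limit. Since $\|u(t)\|_{H^2}\to\infty$ by Lemma \ref{lem:LWP}, we conclude that $\|u_x(t)\|_2\to\infty$.
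\end{proof}

\appendix

\section{Gauge Equivalence and the Exponent $\beta$}\label{app:gauge}

\begin{proof}[Proof of Corollary \ref{cor}]
(a) Since $\int_{-\infty}^x|Q|^2=2\pi+4\arctan2x$, we have
$$Q_{1/2}(x)=-2\sqrt2\,e^{ix}\frac{1-2ix}{(1+2ix)^2}=\sqrt2\int_{-\infty}^1\xi\,e^{(\xi-1)/2}e^{ix\xi}\,d\xi .$$
Equation \eqref{DNLS} can be written $u_t=-\partial_x(Du+|u|^2u)$, and $e^{it}Q_{1/2}(x-2t)$ solves it. Hence the Fourier transform of $DQ_{1/2}+|Q|^2Q_{1/2}$ is $2-1/\xi$ times that of $Q_{1/2}$. By Plancherel's theorem,
\begin{align*}
\sfm&=\frac{8\pi}e\int_{-\infty}^1\Gamma_\infty(\xi)\,\xi^2e^\xi\,d\xi=\frac{8\pi}e\big((e-2)\gamma_++2\gamma_-\big),\\
\sfm-\sfp&=\frac{8\pi}e\int_{-\infty}^1\Gamma_\infty(\xi)(\xi-\xi^2)e^\xi\,d\xi=\frac{8\pi}e\big((3-e)\gamma_+-3\gamma_-\big).
\end{align*}
Both are positive exactly on the stated range, and \eqref{betaKN} follows.

(b) For $\Gamma\equiv\gamma$ we have $\sfm=8\pi\gamma$. Since $H_1^\nu(Q_\nu)=0$ and $\int|Q|^4=16\pi$,
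$$\sfp=2\gamma\Big(H_1^\nu(Q_\nu)+\nu\int|Q|^4\Big)=32\pi\nu\gamma .$$
Thus $\beta=1-4\nu$. To obtain data of small mass, solve backward in time from a point of $\calO$. The mass is $e^{2\gamma t}M(0)\le M(0)<4\pi$ for $t\le0$. The proofs of Lemma \ref{lem:LWP} and Proposition \ref{prop:threshold} apply in either direction of time, so the solution exists for all $t<0$. By continuous dependence, each $u(t)$ with $t<0$ has a neighborhood which the flow carries into $\calO$.
\end{proof}

\section{The Darboux Matrix}\label{app:darboux}

We prove Lemma \ref{lem:alg}. Let $d=\Delta|f|^2=\zeta|f_1|^2-\bar\zeta|f_2|^2$, so that $dw=\bar d\psi+2\kappa f_1\bar f_2$. Since $\zeta^2-\bar\zeta^2=i\kappa$,
\begin{equation}\label{d1}
\zeta d-\bar\zeta\bar d=i\kappa|f_1|^2,\qquad\bar\zeta d-\zeta\bar d=i\kappa|f_2|^2 .
\end{equation}
The equation $f'=U_\psi(\zeta)f$ gives
\begin{equation}\label{d2}
d'=-\kappa\big(\zeta|f_1|^2+\bar\zeta|f_2|^2\big)+i\kappa\psi\bar f_1f_2 .
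\end{equation}
Hence $|d|^2\vartheta'=\Imag(\bar dd')=\kappa^2|f_1f_2|^2+\kappa\Real(\bar d\psi\bar f_1f_2)$. This is the first identity in \eqref{dens}.

\emph{Proof of (i).} We have $\tilde f=(\bar f_2,\bar f_1)^T/|d|$. By the identity just proved, the first component of $\tilde f'=U_w(\zeta)\tilde f$ is equivalent to
$$(\kappa d-d')\bar f_2+(\bar\zeta d\psi-\zeta dw)\bar f_1=0 .$$
This follows from \eqref{d1} and \eqref{d2}. The second component is checked in the same way.

\emph{Proof of (ii).} By \eqref{d1}, $G(\zeta)f=0$. The vector $f^*=(\bar f_2,\bar f_1)^T$ solves the spectral problem at $\bar\zeta$, and $\sigma f$, $\sigma f^*$ solve it at $-\zeta$, $-\bar\zeta$. By the symmetries of $G$, each of these is annihilated by $G$ at the corresponding point. Since $\det G$ is monic of degree four, this determines it.

Differentiating $Gf=0$ shows that $G'+GU_\psi$ annihilates the same four vectors. The zeros of $\det G$ are simple, so $(G'+GU_\psi)G^{-1}$ has no poles and is a quadratic polynomial in $\eta$. Its behavior as $\eta\to\infty$, together with \eqref{w}, shows that its coefficients of $\eta^2$ and $\eta$ are those of $U_w$. At $\eta=0$ it equals $i(\vartheta'+\frac14|\psi|^2)\sigma=\frac i4|w|^2\sigma$. Hence it is $U_w$.

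\emph{Proof of (iii).} If $g^-$ is the Jost solution of $\psi$, then $Gg^-$ is a constant multiple of that of $w$, and
$$(Gg^-)_2=e^{i\vartheta}\eta^2\Big(1+\frac{\kappa\bar sR-\Lam\bar\Delta}{\mu\Delta}\Big)g_2^- .$$
Apply \eqref{logg} to both potentials. The terms of order zero in $\mu$ cancel, leaving
$$\frac i2\sum_{l\ge1}\mu^{-l}\big(\bar wR_l[w]-\bar\psi R_l[\psi]\big)\sim\partial_x\log\Big(1+\frac{\kappa\bar sR-\Lam\bar\Delta}{\mu\Delta}\Big).$$
The imaginary part of the coefficient of $\mu^{-1}$ is the second identity in \eqref{dens}. The integral of the right-hand side over $\R$ is $\log(1-\bar\lam/\mu)-\log(1-\lam/\mu)$, which gives \eqref{shift} for $l\ge1$. The formula for the mass follows from $\vartheta(-\infty)=\pi-\theta$ and $\vartheta(+\infty)=\theta$.

\emph{Proof of (iv).} Normalize $f$ so that $f_t=V_\psi(\zeta)f$. As in (ii), $\tilde V=(G_t+GV_\psi)G^{-1}$ is a polynomial in $\eta$. It is traceless, with even diagonal and odd off-diagonal entries. Its leading term is $-2i\eta^4\sigma$, which is also its limit as $x\to-\infty$. The pair $(U_w,\tilde V)$ has zero curvature. By \eqref{zc}, the difference $B=\tilde V-V_w=\sum_{l=0}^3B_l\eta^l$ satisfies
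$$B'-[U_w,B]=\tfrac i2\Real(\bar w\mathcal E)\,\sigma+\eta\begin{pmatrix}0&\mathcal E\\ \bar{\mathcal E}&0\end{pmatrix},\qquad\mathcal E=w_t-X(w).$$
Write $B_2=b_2\sigma$ and $B_0=b_0\sigma$. The coefficients of $\eta^5$ and $\eta^3$ give $B_3=0$ and $B_1=-ib_2\left(\begin{smallmatrix}0&w\\ \bar w&0\end{smallmatrix}\right)$. That of $\eta^2$ gives $b_2'=0$, so $b_2=0$. That of $\eta$ gives $\mathcal E=2b_0w$ and $\bar{\mathcal E}=-2b_0\bar w$, whence $\Real(\bar w\mathcal E)=0$. The constant term now gives $b_0'=0$. Thus $b_0=0$ and $\mathcal E=0$.

\emph{Proof of (v).} The proof of (i) applies to any nonzero solution $f$, decaying or not. Replacing $f$ by $\tilde f$ leaves $s$ unchanged and replaces $\Delta$ by $-\bar\Delta$. By \eqref{w}, the map $(\psi,f)\mapsto(w,\tilde f)$ is therefore an involution. Applied to the zero potential and the solution $(ie^{i\zeta^2x},e^{-i\zeta^2x})^T$, it produces $S_\lam$ together with an exponentially decaying solution. \qed

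\begin{thebibliography}{99}

\bibitem{BP22} H. Bahouri and G. Perelman, Global well-posedness for the derivative nonlinear Schr\"odinger equation, \emph{Invent. Math.} \textbf{229} (2022), 639--688.

\bibitem{BP26} H. Bahouri and G. Perelman, Global well-posedness for the derivative nonlinear Schr\"odinger equation on the circle, arXiv:2609.10005.

\bibitem{DZ02} P. Deift and X. Zhou, Perturbation theory for infinite-dimensional integrable systems on the line. A case study, \emph{Acta Math.} \textbf{188} (2002), 163--262.

\bibitem{GP87} S. Ghosh and K. Papadopoulos, The onset of Alfv\'enic turbulence, \emph{Phys. Fluids} \textbf{30} (1987), 1371--1387.

\bibitem{GW17} Z. Guo and Y. Wu, Global well-posedness for the derivative nonlinear Schr\"odinger equation in $H^{1/2}(\R)$, \emph{Discrete Contin. Dyn. Syst.} \textbf{37} (2017), 257--264; arXiv:1606.07566.

\bibitem{HKNV} B. Harrop-Griffiths, R. Killip, M. Ntekoume, and M. Vi\c{s}an, Global well-posedness for the derivative nonlinear Schr\"odinger equation in $L^2(\R)$, \emph{J. Eur. Math. Soc.} (2026).

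\bibitem{HKV23} B. Harrop-Griffiths, R. Killip, and M. Vi\c{s}an, Large-data equicontinuity for the derivative NLS, \emph{Int. Math. Res. Not.} (2023), 4601--4642.

\bibitem{HO92} N. Hayashi and T. Ozawa, On the derivative nonlinear Schr\"odinger equation, \emph{Phys. D} \textbf{55} (1992), 14--36.

\bibitem{Hol11} J. Holmer, Dynamics of KdV solitons in the presence of a slowly varying potential, arXiv:1001.1583.

\bibitem{JLPS20} R. Jenkins, J. Liu, P. Perry, and C. Sulem, Global existence for the derivative nonlinear Schr\"odinger equation with arbitrary spectral singularities, \emph{Anal. PDE} \textbf{13} (2020), 1539--1578.

\bibitem{KM77} V. I. Karpman and E. M. Maslov, Perturbation theory for solitons, \emph{Sov. Phys. JETP} \textbf{46} (1977), 281--291.

\bibitem{KN78} D. J. Kaup and A. C. Newell, An exact solution for a derivative nonlinear Schr\"odinger equation, \emph{J. Math. Phys.} \textbf{19} (1978), 798--801.

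\bibitem{LPS16} J. Liu, P. Perry, and C. Sulem, Global existence for the derivative nonlinear Schr\"odinger equation by the method of inverse scattering, \emph{Comm. Partial Differential Equations} \textbf{41} (2016), 1692--1760.

\bibitem{LSS13} X. Liu, G. Simpson, and C. Sulem, Focusing singularity in a derivative nonlinear Schr\"odinger equation, \emph{Phys. D} \textbf{262} (2013), 48--58.

\bibitem{MMR15} Y. Martel, F. Merle, and P. Rapha\"el, Blow up for the critical gKdV equation III: exotic regimes, arXiv:1209.2510.

\bibitem{MP12} T. Mizumachi and D. Pelinovsky, B\"acklund transformation and $L^2$-stability of NLS solitons, \emph{Int. Math. Res. Not.} (2012), 2034--2067.

\bibitem{M76} E. Mj{\o}lhus, On the modulational instability of hydromagnetic waves parallel to the magnetic field, \emph{J. Plasma Phys.} \textbf{16} (1976), 321--334.

\bibitem{PSS17} D. Pelinovsky, A. Saalmann, and Y. Shimabukuro, The derivative NLS equation: global existence with solitons, \emph{Dyn. Partial Differ. Equ.} \textbf{14} (2017), 271--294.

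\bibitem{SLPS10} G. S\'anchez-Arriaga, D. Laveder, T. Passot, and P.-L. Sulem, Quasicollapse of oblique solitons of the weakly dissipative derivative nonlinear Schr\"odinger equation, \emph{Phys. Rev. E} \textbf{82} (2010), 016406.

\bibitem{SWY26} J. Shen, Y. Wu, and C. Yang, Orbital stability of solitary wave solutions of the derivative nonlinear Schr\"odinger equation in the endpoint case, arXiv:2610.15507.

\bibitem{Sp86} S. R. Spangler, The evolution of nonlinear Alfv\'en waves subject to growth and damping, \emph{Phys. Fluids} \textbf{29} (1986), 2535--2547.

\bibitem{TVZ07} T. Tao, M. Vi\c{s}an, and X. Zhang, The nonlinear Schr\"odinger equation with combined power-type nonlinearities, \emph{Comm. Partial Differential Equations} \textbf{32} (2007), 1281--1343.

\bibitem{TF80} M. Tsutsumi and I. Fukuda, On solutions of the derivative nonlinear Schr\"odinger equation. Existence and uniqueness theorem, \emph{Funkcial. Ekvac.} \textbf{23} (1980), 259--277.

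\bibitem{WH24} R. W. S. Westdorp and H. J. Hupkes, Soliton amplification in the Korteweg--de Vries equation by multiplicative forcing, arXiv:2404.01755.

\bibitem{Wu13} Y. Wu, Global well-posedness for the nonlinear Schr\"odinger equation with derivative in energy space, \emph{Anal. PDE} \textbf{6} (2013), 1989--2002.

\bibitem{Wu15} Y. Wu, Global well-posedness on the derivative nonlinear Schr\"odinger equation, \emph{Anal. PDE} \textbf{8} (2015), 1101--1112.

\bibitem{WM84} J. Wyller and E. Mj{\o}lhus, A perturbation theory for Alfv\'en solitons, \emph{Phys. D} \textbf{13} (1984), 234--246.

\end{thebibliography}

\end{document}
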